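\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,microtype}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\horo}{\mathsf h}
\newcommand{\geo}{\mathsf g}
\newcommand{\tc}{\mathsf h^{\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\Cb}{\mathscr C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

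\title[Correlations of time-changes]{Sharp expansions for the correlations of time-changes of horocycle flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth time-change of the horocycle flow on a compact hyperbolic surface is usually not isomorphic to the horocycle flow. We show that the correlations of the two flows nevertheless have the same asymptotics, whatever the spectral gap. They differ by at most the cube of the equidistribution rate of horocycles. For a gap above $1/4$ this error is $O(t^{-3/2})$, and it is optimal. The estimate is the first step of an expansion to all orders, which can be differentiated term by term. This strengthens a theorem of Ravotti and proves the decay he conjectured for coboundaries. We also obtain Ratner's mixing rates for time-changes on surfaces of finite area, and in any smooth $\SL_2(\R)$-action with a spectral gap. In the presence of cusps, the asymptotics persist under Kushnirenko's condition and can fail without it.
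\end{abstract}

\maketitle

\section{Introduction}

The horocycle flow on a compact hyperbolic surface is one of the few parabolic systems whose correlations are understood in detail, because representation theory gives their exact rate of decay \cite{Rat1}. Changing the speed along the orbits destroys the algebraic structure. By \cite{Rat2,FlaFo}, the new flow is typically not measurably isomorphic to the old one, and one would like to know how much of the description of the correlations survives.

Smooth time-changes are mixing, by work of Kushnirenko \cite{Kus} and Marcus \cite{Mar}, and their spectrum is absolutely continuous \cite{FU,Tie}. Forni and Ulcigrai \cite{FU} bounded their correlations polynomially, with half of Ratner's exponent. For unipotent flows on finite volume quotients, Ravotti \cite{Rav3} obtained a smaller fraction of the homogeneous exponent. The work closest to ours is Ravotti's recent paper \cite{Rav}, which reaches Ratner's exponent on compact surfaces and finds the leading term when the spectral gap is below $1/4$. Here we determine the asymptotics for every spectral gap and to every order.

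\medskip

We first describe the setting. Let $M=\Gamma\backslash\SL_2(\R)$ be compact, with invariant probability measure $\vol$, and let
\[
X=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad
U=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
V=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
The geodesic and horocycle flows are $\geo_t(x)=x\exp(tX)$ and $\horo_t(x)=x\exp(tU)$. Let $\square=-X^2+X-UV$ be the Casimir operator, and let $\mu_0$ be the bottom of its positive spectrum. Write $\nu(\mu)=\sqrt{1-4\mu}\in\R_{\geq0}\cup i\R_{>0}$ and $\nu_0=\Re\,\nu(\mu_0)$. For $t\geq 1$, horocycle arcs of length $t$ equidistribute at the rate
\[
\rho(t)=\begin{cases}t^{-\frac{1-\nu_0}{2}}&\text{if }\mu_0\neq1/4,\\ t^{-\frac12}(1+\log t)&\text{if }\mu_0=1/4.\end{cases}
\]
The Sobolev spaces $W^s(M)$ are defined by the elliptic operator $\square-\frac12(U-V)^2$.

Given a positive function $\alpha$ with $\vol(\alpha)=1$, the time-change $\tc_t$ is the flow of $U_\alpha=\alpha^{-1}U$, with invariant measure $\vol_\alpha=\alpha\vol$. We set
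\[
c_t(w,v)=\int_M w\circ\horo_t\cdot v\,\vol,\qquad c^\alpha_t(f,\ell)=\int_M f\circ\tc_t\cdot\ell\,\vol_\alpha .
\]
Throughout, $f$ and $\ell$ are complex functions with $\vol_\alpha(f)=\vol_\alpha(\ell)=0$.

\begin{theorem}[{\cite[Theorem 2]{Rav}}]\label{thm:Rav}
There is $\delta_0>0$ such that, for $\alpha,f,\ell\in W^7(M)$,
\[
c^\alpha_t(f,\ell)=\begin{cases}O(t^{-1})&\text{if }\mu_0>1/4,\\ O(t^{-1}(\log t)^2)&\text{if }\mu_0=1/4,\\ \cC_\alpha(f,\ell)\,t^{-1+\nu_0}+O(t^{-1+\nu_0-\delta_0})&\text{if }\mu_0<1/4,\end{cases}
\]
where $\cC_\alpha$ is a bilinear form.
\end{theorem}

Our main result has the same hypotheses.

\begin{theorem}\label{thm:main}
Let $\alpha\in W^7(M)$. There exists $C_\alpha>0$ such that, for all $f,\ell\in W^7(M)$ and $t\geq2$,
\begin{equation}\label{eq:main}
\big|c^\alpha_t(f,\ell)-c_t(\alpha f,\alpha\ell)\big|\leq C_\alpha\|f\|_{W^7}\|\ell\|_{W^7}\,\rho(t)^3 .
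\end{equation}
Consequently, there are bilinear forms $\cC^\pm_\mu$, independent of $\alpha$, such that
\[
c^\alpha_t(f,\ell)=\sum_{\substack{\mu\in\Spec(\square)\\ \mu>0}}\ \sum_\pm\cC^\pm_\mu(\alpha f,\alpha\ell)\,t^{-1\pm\nu(\mu)}+O\big(\|f\|_{W^7}\|\ell\|_{W^7}\,\rho(t)^3\big).
\]
The coefficients are absolutely summable. For $\mu=1/4$, the two powers are to be read as $t^{-1}\log t$ and $t^{-1}$.
\end{theorem}

If $\mu_0>1/4$, then $t\,c^\alpha_t(f,\ell)$ is an almost periodic function of $\log t$, up to $O(t^{-1/2})$. In this case \cite[Proposition 3]{Rav} bounds the left-hand side of \eqref{eq:main}, for observables in the principal series, by a multiple of $\|\alpha-1\|_{W^7}^{1/2}\,t^{-1}$, which has the order of the main term. If $\mu_0=1/4$, the bound $t^{-1}(\log t)^2$ is replaced by an asymptotic formula of order $t^{-1}\log t$. If $\mu_0<1/4$, we obtain all terms above $t^{-3(1-\nu_0)/2}$. At the order $\rho(t)^3$, the two flows do differ.

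\begin{proposition}\label{prop:sharp}
Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\mu_0>1/4$;
\item[(b)] $\mu_0\leq1/4$, $\mu_0\neq2/9$, and some real Laplace eigenfunction $\varphi$ on $\Gamma\backslash\mathbb H$ with eigenvalue $\mu_0$ satisfies $\vol(\varphi^3)\neq0$.
\end{itemize}
Then there are smooth $\alpha,f,\ell$ for which the left-hand side of \eqref{eq:main} is not $o(\rho(t)^3)$.
\end{proposition}

The difference can be expanded to all orders in terms of the unperturbed flow. For $k\geq0$, define
\[
\cT_k(t)=\frac{(-1)^k}{k!}\,\frac{\diff^k}{\diff t^k}\int_M\Big(\int_0^t(\alpha-1)\circ\horo_r\diff r\Big)^k\,(\alpha f)\circ\horo_t\cdot\alpha\ell\,\vol .
\]
Thus $\cT_0(t)=c_t(\alpha f,\alpha\ell)$. We will see that $\cT_k=O(\rho^{k+2})$ for smooth data.

\begin{theorem}\label{thm:expansion}
Let $n,j\geq0$ be integers, let $s=n+j+6$, and let $\alpha\in W^s(M)$. There exists $C>0$ such that, for all $f,\ell\in W^s(M)$ and $t\geq2$,
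\[
\bigg|\frac{\diff^j}{\diff t^j}\Big(c^\alpha_t(f,\ell)-\sum_{k<n}\cT_k(t)\Big)\bigg|\leq C\|f\|_{W^s}\|\ell\|_{W^s}\,t^{-j}\rho(t)^{n+2}.
\]
\end{theorem}

For $j=1$, the next statement gives the rate conjectured in the footnote preceding \cite[Theorem 4]{Rav}. That theorem gives the rate $\rho(t)/t$, and spectral densities which are bounded away from the origin.

\begin{corollary}\label{cor:cob}
If $\alpha,f,\ell\in W^{7+j}(M)$, then $c^\alpha_t(U_\alpha^jf,\ell)=O(t^{-1-j+\nu_0})$, with an extra factor $\log t$ if $\mu_0=1/4$. If $\alpha$ and $f$ are smooth, the spectral measure of $f$ has a smooth density on $\R\setminus\{0\}$.
\end{corollary}

\medskip

The method also works without compactness. Let $\SL_2(\R)$ act smoothly on a manifold $M$, preserving an ergodic probability measure $\vol$, and assume that $\mu_0>0$. We call this an \emph{action with a spectral gap}. Let $\Cb^k(M)$ be the space of functions whose derivatives of order at most $k$ along $X,U,V$ are continuous and bounded. We always assume $\inf\alpha>0$.

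\begin{theorem}\label{thm:general}
Consider an action with a spectral gap, and let $\alpha\in\Cb^5(M)$. For all $f,\ell\in\Cb^5(M)$ and $t\geq2$,
\[
\big|c^\alpha_t(f,\ell)-c_t(\alpha f,\alpha\ell)\big|\leq C_\alpha\|f\|_{\Cb^5}\|\ell\|_{\Cb^5}\,E(t),\qquad E(t)=t^{-1+\nu_0}.
\]
In particular, $c^\alpha_t(f,\ell)=O(t^{-1+\nu_0})$, with an extra factor $\log t$ if $\mu_0=1/4$.

If $\Spec(\square)\cap(0,1/4)$ is finite, as it is for every lattice in $\SL_2(\R)$, one can take $E(t)=\max\{t^{-1},t^{-3(1-\nu_0)/2}\}$, multiplied by $(1+\log t)^3$ if $\mu_0=2/9$.
\end{theorem}

By the Jacobson--Morozov theorem, this covers unipotent flows on finite volume quotients of linear semisimple groups, whenever the associated $\SL_2(\R)$-action has a spectral gap. Some of those flows mix faster than $t^{-1}$, and we do not recover such rates. On surfaces with cusps, however, the error $t^{-1}$ is optimal. It can be improved under the condition of \cite{Kus}.

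\begin{theorem}\label{thm:cusps}
Let $M=\Gamma\backslash\SL_2(\R)$, where $\Gamma\ni-\Id$ is a non-uniform lattice.
\begin{itemize}
\item[(a)] If $\mu_0>2/9$, $\alpha,f,\ell\in\Cb^\infty(M)$ and $\inf(\alpha-X\alpha)>0$, then $c^\alpha_t(f,\ell)-c_t(\alpha f,\alpha\ell)=o(t^{-1})$.
\item[(b)] There are $\alpha\in\Cb^\infty(M)$ with $\alpha-X\alpha\geq0$, a real number $\omega\neq0$, and smooth compactly supported $f,\ell$, with $f$ a coboundary, such that
\[
c^\alpha_t(f,\ell)=t^{-1}e^{i\omega t}+O(t^{-2}),\qquad\text{while}\qquad c_t(\alpha f,\alpha\ell)=o(t^{-1}).
\]
\end{itemize}
\end{theorem}

The proofs have two steps. First, we view $c^\alpha_t$ as the density of the push-forward of a measure on $M\times\R_{>0}$, and expand it in powers of $\alpha-1$ as in the Lagrange inversion formula. The remainder is controlled by repeated integration by parts. This is the shearing mechanism of \cite{Kus,Mar,FU}, which is also used in infinitesimal form in \cite{Tie,Rav}. Second, we write $\cT_k$ as a derivative of the mean of an iterated ergodic integral of length $k+2$, and bound such integrals by the dyadic argument of Young and Lyons \cite{You,Lyo}. When $\mu_0\geq1/4$, double integrals are critical for that argument, and we treat them by renormalization.

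\medskip

\paragraph{\textbf{Notation}}
\begin{itemize}
\item We write $S_tw=\int_0^tw\circ\horo_r\diff r$ and $A_tw=S_tw/t$.
\item We put $\rho(t)=1$ for $0<t\leq1$, and $R(t)=t\rho(t)$. The function $t^{-1/2}R(t)$ is nondecreasing on $\R_{>0}$.
\item Constants implied by $\ll$ may depend on $M$, on $\alpha$, and on fixed parameters and cutoffs. We normalize $f$ and $\ell$ to have norm at most $1$ in the space under consideration.
\end{itemize}

\section{Preliminaries}

Up to the end of Section \ref{sec:key}, we work with any action with a spectral gap, unless compactness is mentioned.

\subsection{Time-changes}

The functions
\[
a=\alpha-1,\qquad F=\alpha f,\qquad L=\alpha\ell
\]
have zero average for $\vol$. Fix $K$ with $K^{-1}\leq\alpha\leq K$. For $\eps\in[0,1]$, let $\alpha_\eps=1+\eps a$ and
\[
\eta_\eps(x,r)=S_r\alpha_\eps(x)=r+\eps S_ra(x).
\]
Let $\tau_\eps(x,\cdot)$ be the inverse of $\eta_\eps(x,\cdot)$. Then $\horo^{\alpha_\eps}_t(x)=\horo_{\tau_\eps(x,t)}(x)$, and $\tau_\eps(x,t)\in[t/K,Kt]$ for $t>0$. We will use the commutation relations
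\begin{equation}\label{eq:comm}
\begin{gathered}
\horo_r\circ\geo_s=\geo_s\circ\horo_{e^sr},\qquad X(w\circ\horo_r)=[(X+rU)w]\circ\horo_r,\\
V(w\circ\horo_r)=[(V-2rX-r^2U)w]\circ\horo_r.
\end{gathered}
\end{equation}

\subsection{Ergodic integrals and correlations of the horocycle flow}

The results of this subsection are essentially known \cite{Rat1,Bur,FlaFo,Rav1,FlaRav,Rav}. We derive them by Ratner's method, to have them with the regularity we need.

Let $z_\pm=z_\pm(\mu)=(-1\pm\nu(\mu))/2$. Put $q_\mu(T)=(e^{z_+T}-e^{z_-T})/\nu(\mu)$, with $q_{1/4}(T)=Te^{-T/2}$. A solution of $y''+y'+\mu y=b$ satisfies
\begin{equation}\label{eq:ode1}
y(T)=(q_\mu'+q_\mu)(T)\,y(0)+q_\mu(T)\,y'(0)+\int_0^Tq_\mu(T-s)\,b(s)\diff s.
\end{equation}
Here $|q_\mu(T)|+|q_\mu'(T)|\ll\rho(e^T)$, uniformly in $\mu\geq\mu_0$ and $T\geq 0$. If $\mu\leq0$, then $z_+\geq0$ and $z_-\leq-1$. If in addition $y,y'\to0$ and $b$ decays exponentially, we solve for $y'-z_-y$ from infinity and get
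\begin{equation}\label{eq:ode2}
y(T)=e^{z_-T}y(0)-\int_0^T\!\!\int_s^\infty e^{z_-(T-s)+z_+(s-s')}\,b(s')\diff s'\diff s.
\end{equation}

\begin{lemma}\label{lem:ergodic}
If $\vol(w)=0$, then $\|A_tw\|_2\ll\rho(t)\|w\|_{W^1}$ for all $t>0$. If $M$ is compact, then also $\|A_tw\|_\infty\ll\rho(t)\|w\|_{W^3}$.
\end{lemma}

\begin{proof}
We may assume that $w$ is a smooth vector and that $t=e^T\geq1$. Put
\[
P_Tw=(A_{e^T}w)\circ\geo_{-T}=\int_0^1w\circ\geo_{-T}\circ\horo_u\diff u.
\]
Since $\partial_TP_Tw=-P_TXw$ and $X^2-X=-\square-UV$, we have
\begin{equation}\label{eq:odeP}
(\partial_T^2+\partial_T+\square)P_Tw=-e^{-T}(Vw\circ\horo_{e^T}-Vw)\circ\geo_{-T}.
\end{equation}
The horocycle flow is ergodic, so $P_Tw$ and $P_TXw$ tend to $0$ in $L^2$. Apply \eqref{eq:ode1} on the spectral subspace $\square\geq\mu_0$, and \eqref{eq:ode2} on the subspace $\square\leq0$. As $\square$ commutes with the action, this writes $P_Tw$ as a superposition of translates of functions $m(\square)u$, with $u\in\{w,Xw,Vw\}$. Counting each multiplier $m$ with weight $\sup|m|$, the total weight is
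\[
\ll\rho(e^T)+\int_0^Te^{-s}\rho(e^{T-s})\diff s+(1+T)e^{-T}\ll\rho(e^T).
\]
Finally, $\|m(\square)u\|_2\leq\sup|m|\,\|u\|_2$. If $M$ is compact, Sobolev embedding gives $\|m(\square)u\|_\infty\ll\sup|m|\,\|u\|_{W^2}$.
\end{proof}

For zero-average $w,v$ and $t\geq1$, Ratner's theorem \cite[Theorem 2]{Rat1} states that
\begin{equation}\label{eq:Ratner}
|c_t(w,v)|\ll\|w\|_{W^3}\|v\|_{W^3}\,t^{-1+\nu_0},
\end{equation}
with an extra factor $1+\log t$ if $\mu_0=1/4$. Since $X$ and $V$ are skew-symmetric, \eqref{eq:comm} gives
\begin{align}
t\partial_tc_t(w,v)&=-c_t(Xw,v)-c_t(w,Xv),\label{eq:cX}\\
t\partial_tc_t(w,v)&=-2c_t(Xw,v)+t^{-1}\big(c_t(Vw,v)+c_t(w,Vv)\big).\label{eq:cV}
\end{align}
Apply \eqref{eq:cV} twice, and use \eqref{eq:cX} for the remaining time derivatives, including $c_t(UVw,v)=\partial_tc_t(Vw,v)$. In the variable $T=2\log t$, we obtain
\begin{equation}\label{eq:odec}
(\partial_T^2+\partial_T)\,c_t(w,v)+c_t(\square w,v)=t^{-1}e_t(w,v).
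\end{equation}
Here $e_t(w,v)$ is a fixed linear combination of terms $c_t(D_1w,D_2v)$, where $D_1,D_2$ are monomials in $X,V$ of degree at most $2$.

\begin{lemma}\label{lem:corr}
Let $M$ be compact, let $\vol(w)=\vol(v)=0$, and let $t\geq1$.
\begin{itemize}
\item[(a)] We have $\big|\int_0^tc_r(w,v)\diff r\big|\ll t\rho(t)^2\|w\|_{W^4}\|v\|_{W^4}$.
\item[(b)] With the convention of Theorem \ref{thm:main},
\[
c_t(w,v)=\sum_{\mu>0,\,\pm}\cC^\pm_\mu(w,v)\,t^{-1\pm\nu(\mu)}+O\big(\|w\|_{W^5}\|v\|_{W^5}\,\rho(t)^3\big),
\]
where the $\cC_\mu^\pm$ are bilinear and $\sum|\cC^\pm_\mu(w,v)|\ll\|w\|_{W^5}\|v\|_{W^5}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\mu_0\leq1/4$, integrate \eqref{eq:Ratner}. If $\mu_0>1/4$, we adapt an argument from \cite[Section 3.3]{Rav}. Let $w,v$ have norm one in $W^4$. Then $w_1=(4\square-1)^{-1}w$ is bounded in $W^4$, and \eqref{eq:odec} reads
\[
c_t(w,v)=-\partial_t\big[t\,(t\partial_t+1)c_t(w_1,v)\big]+4t^{-1}e_t(w_1,v).
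\]
The bracket is bounded, by \eqref{eq:cX} and \eqref{eq:Ratner}. Interpolating \eqref{eq:Ratner} with the trivial $L^2$ bound gives $|e_t(w_1,v)|\ll t^{-2/3}$. Integrating in $t$ proves the claim.

(b) Fix $\kappa$ strictly between $(3-\nu_0)/4$ and $1-\nu_0/2$, different from all the numbers $-\Re z_\pm(\mu)$. Then $1/2<\kappa<1$ and $e^{-\kappa T}\leq\rho(t)^3$. Decompose $w$ and $v$ into eigenfunctions $w_\mu,v_\mu$ of $\square$, and put $N_\mu=\|w_\mu\|_{W^5}\|v_\mu\|_{W^5}$. By \eqref{eq:odec} and \eqref{eq:Ratner}, the function $y(T)=c_t(w_\mu,v_\mu)$ solves $y''+y'+\mu y=O(N_\mu e^{-\kappa T})$.

If $\mu\leq0$, then \eqref{eq:ode2} gives $y=O(N_\mu e^{-\kappa T})$. If $\mu>0$, expand $q_\mu$ in \eqref{eq:ode1}, and write $\int_0^T=\int_0^\infty-\int_T^\infty$ for the exponentials with $\Re z_\pm>-\kappa$. This gives the stated terms, with coefficients $O(N_\mu)$ and error $O(N_\mu e^{-\kappa T})$. The other exponentials go into the error. The constants are uniform because the spectrum is discrete, and we sum over $\mu$ by the Cauchy--Schwarz inequality.
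\end{proof}

\subsection{Iterated ergodic integrals}

For a word $\mathbf w=(w_1,\dots,w_k)$ of bounded continuous functions, define
\[
I_t(\mathbf w)=\int_{0<r_1<\dots<r_k<t}\ \prod_{i=1}^kw_i\circ\horo_{r_i}\diff r_1\cdots\diff r_k,\qquad J_t(\mathbf w)=\int_MI_t(\mathbf w)\vol,
\]
with $I_t=1$ for the empty word.

\begin{lemma}\label{lem:T}
The function $t^{k+2+j}\,\partial_t^j\cT_k(t)$ is a linear combination, with constant coefficients, of the functions
\[
J_t(X^{n_0}L,X^{n_1}a,\dots,X^{n_k}a,X^{n_{k+1}}F),\qquad n_0+\dots+n_{k+1}\leq k+2+j.
\]
\end{lemma}

\begin{proof}
For a word of length $l\geq2$, invariance of the measure gives
\begin{equation}\label{eq:J2}
J_t(\mathbf w)=\int_0^t(t-r)\int_Mw_1\cdot I_r(w_2,\dots,w_{l-1})\cdot w_l\circ\horo_r\,\vol\diff r.
\end{equation}
With $k$ letters $a$, we have $I_r(a,\dots,a)=(S_ra)^k/k!$. Hence
\[
\cT_k(t)=(-\partial_t)^{k+2}J_t(L,a,\dots,a,F).
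\]
By \eqref{eq:comm}, $J_{e^{-s}t}(\mathbf w)=e^{-ls}J_t(w_1\circ\geo_s,\dots,w_l\circ\geo_s)$. Differentiating at $s=0$ gives
\[
t\partial_tJ_t(\mathbf w)=\sum_iJ_t(w_1,\dots,(1-X)w_i,\dots,w_l).
\]
The claim follows, since $t^m\partial_t^m$ is a polynomial of degree $m$ in $t\partial_t$.
\end{proof}

\section{Mixing-via-shearing to all orders}

\subsection{Correlations as densities}

Let $\Psi$ be a continuous function on $M\times\R_{>0}$, bounded when $r$ stays in a compact set. Define
\[
\Pi_\eps\Psi(t)=\int_M\frac{\Psi(x,\tau_\eps(x,t))}{\alpha_\eps(\horo_{\tau_\eps(x,t)}x)}\,\vol .
\]
This function is continuous in $(\eps,t)$. The substitution $t=\eta_\eps(x,r)$ shows that it is characterized by
\begin{equation}\label{eq:push}
\int_0^\infty\phi(t)\,\Pi_\eps\Psi(t)\diff t=\int_0^\infty\!\!\int_M\phi(\eta_\eps)\,\Psi\,\vol\diff r
\end{equation}
for all test functions $\phi$ on $\R_{>0}$. With $\Phi(x,r)=F(\horo_rx)L(x)$ and $S(x,r)=S_ra(x)$, we have
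\[
c^\alpha_t(f,\ell)=\Pi_1\Phi(t),\qquad\cT_k=\frac{(-\partial_t)^k}{k!}\,\Pi_0(S^k\Phi).
\]

The vector field $Z=X-r\partial_r$ has flow $(x,r)\mapsto(\geo_sx,e^{-s}r)$, which preserves the measure $\vol\otimes\diff r/r$. By \eqref{eq:comm},
\begin{equation}\label{eq:Z}
Z(w\circ\horo_r)=(Xw)\circ\horo_r,\qquad Z(A_rw)=A_r(Xw).
\end{equation}
So the $Z$-derivatives of $\Phi$ are bounded, whereas
\[
Z\eta_\eps=-r\sigma_\eps,\qquad\text{where}\quad\sigma_\eps=A_r(\alpha_\eps-X\alpha_\eps)=1-\eps+\eps\sigma_1 .
\]
The function $\sigma_\eps$ is the rate at which geodesic arcs are sheared.

\begin{lemma}\label{lem:shear}
Let $k,m\geq0$ and $a\in\Cb^{m+1}(M)$. Suppose that $\Psi,Z\Psi,\dots,Z^m\Psi$ are continuous and bounded, and that $\sigma_\eps\geq c>0$ on the support of $\Psi$. Then $\Pi_\eps(S^k\Psi)$ is $m$ times continuously differentiable and, uniformly in $\eps$,
\[
\big|\partial_t^m\Pi_\eps(S^k\Psi)(t)\big|\ll t^{k-m}\,\Pi_\eps\Big(\max_{i\leq m}|A_rX^ia|^k\cdot\max_{i\leq m}|Z^i\Psi|\Big)(t).
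\]
For a given $t$, the hypotheses are needed only for $r$ in a neighbourhood of $[t/K,Kt]$.
\end{lemma}

\begin{proof}
Put $\cL G=r^{-1}Z(G/\sigma_\eps)$ for functions $G$ supported where $\sigma_\eps\geq c$. Integrating by parts,
\[
\iint\phi'(\eta_\eps)\,G\,\vol\diff r=-\iint Z[\phi(\eta_\eps)]\,\frac{G}{\sigma_\eps}\,\vol\frac{\diff r}{r}=\iint\phi(\eta_\eps)\,\cL G\,\vol\diff r.
\]
By \eqref{eq:push}, this says that $-\partial_t\Pi_\eps G=\Pi_\eps\cL G$. Hence $(-\partial_t)^m\Pi_\eps(S^k\Psi)=\Pi_\eps\cL^m(S^k\Psi)$.

Now $S^k=r^k(A_ra)^k$ and $\cL(r^pG)=r^{p-1}(Z-p)(G/\sigma_\eps)$. By \eqref{eq:Z}, the function $\cL^m(S^k\Psi)$ is a finite sum of terms
\[
r^{k-m}\,B\cdot Z^{i_0}\Psi\cdot A_rX^{i_1}a\cdots A_rX^{i_k}a,\qquad i_0,\dots,i_k\leq m.
\]
Here $B$ is a polynomial in $1/\sigma_\eps$ and the $Z^i\sigma_\eps$ with $i\leq m$, so it is bounded. Since $\Pi_\eps$ involves only $r\in[t/K,Kt]$ at time $t$, the lemma follows.
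\end{proof}

\subsection{The key lemma}\label{sec:key}

\begin{lemma}\label{lem:key}
Let $N\geq1$ and $j\geq0$. Let $a\in\Cb^{N+j+1}(M)$ and $F,L\in\Cb^{N+j}(M)$, and put
\[
a^*_t(x)=\max_{i\leq N+j}\ \sup_{t/K\leq r\leq Kt}|A_rX^ia(x)|.
\]
The estimate
\[
\Big|\partial_t^j\Big(c^\alpha_t(f,\ell)-\sum_{k<N}\cT_k(t)\Big)\Big|\ll t^{-j}\int_M(a^*_t)^N\vol
\]
holds in each of the following cases:
\begin{itemize}
\item[(a)] $\sigma_1\geq c>0$ on $M\times[r_0,\infty)$, and $t>Kr_0$;
\item[(b)] $j=0$ and $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Taylor's formula to $\eps\mapsto\phi(r+\eps S)$ in \eqref{eq:push}. In the sense of distributions, we get
\begin{equation}\label{eq:Taylor}
\Pi_1\Psi=\sum_{k<N}\frac{(-\partial_t)^k}{k!}\Pi_0(S^k\Psi)+\int_0^1\frac{(1-\eps)^{N-1}}{(N-1)!}\,(-\partial_t)^N\Pi_\eps(S^N\Psi)\diff\eps .
\end{equation}
In case (a), we have $\sigma_\eps\geq\min\{1,c\}$ for $r\geq r_0$. Take $\Psi=\Phi$, and apply Lemma \ref{lem:shear} with $k=N$ and $m=N+j$.

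In case (b), let $\chi$ be a smooth function supported in $[1/2,3/2]$ and equal to $1$ on $[3/4,5/4]$. Take $\Psi=\chi(\sigma_1)\Phi$. On its support $\sigma_\eps\geq1/2$, so the remainder in \eqref{eq:Taylor} is bounded as before. It remains to bound $\Pi_1(\Phi-\Psi)$, and $\partial_t^k\Pi_0(S^k(\Phi-\Psi))$ for $k<N$. The function $\Phi-\Psi$ and its $Z$-derivatives are bounded, and they vanish unless $|A_ra-A_rXa|\geq1/4$. Use the definition of $\Pi_1$ for the first term, and Lemma \ref{lem:shear} with $\sigma_0=1$ for the others. All of them are
\[
\ll\vol\{a^*_t\geq1/8\}\ll\int_M(a^*_t)^N\vol.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:expansion}}

Let $M$ be compact. Lemma \ref{lem:shear} alone gives $\cT_k=O(\rho^k)$. The two missing powers of $\rho$ come from the following estimate, which we prove in the next section.

\begin{proposition}\label{prop:iterated}
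Let $w_1,\dots,w_k$ have zero average, and let $t\geq1$.
\begin{itemize}
\item[(a)] For every $\gamma\in(\frac{1+\nu_0}{2},1)$, we have $\|I_t(\mathbf w)\|_\infty\ll t^{k\gamma}\prod_i\|w_i\|_{W^3}$.
\item[(b)] We have $\|I_t(\mathbf w)\|_\infty\ll R(t)^k\prod_i\|w_i\|_{W^4}$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
The space $W^s(M)$ is an algebra which embeds in $\Cb^{s-2}(M)$. So $a,F,L$ are bounded in both spaces. For bounded $t$, the claim follows from $\partial_t^jc^\alpha_t(f,\ell)=c^\alpha_t(U_\alpha^jf,\ell)$ and Lemma \ref{lem:T}. We may therefore assume that $t$ is large.

Take $N=n+2$. By Lemma \ref{lem:ergodic}, $\sigma_1\to1$ uniformly as $r\to\infty$, and $a^*_t\ll\rho(t)$. Lemma \ref{lem:key}(a) gives
\[
\Big|\partial_t^j\Big(c^\alpha_t(f,\ell)-\sum_{k\leq n+1}\cT_k(t)\Big)\Big|\ll t^{-j}\rho(t)^{n+2}.
\]
We bound the last two terms of the sum by Lemma \ref{lem:T}. For $k=n$, the letters carry at most $s-4$ derivatives. Proposition \ref{prop:iterated}(b) yields
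\[
|\partial_t^j\cT_n(t)|\ll t^{-n-2-j}R(t)^{n+2}=t^{-j}\rho(t)^{n+2}.
\]
For $k=n+1$, they carry at most $s-3$ derivatives. Proposition \ref{prop:iterated}(a) yields $|\partial_t^j\cT_{n+1}(t)|\ll t^{-j-(n+3)(1-\gamma)}$. This is at most $t^{-j}\rho(t)^{n+2}$ if $\gamma$ is close enough to $(1+\nu_0)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=1$ and $j=0$ in Theorem \ref{thm:expansion}, and apply Lemma \ref{lem:corr}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cob}]
Theorem \ref{thm:expansion} with $n=1$ gives
\[
c^\alpha_t(U_\alpha^jf,\ell)=\partial_t^jc_t(F,L)+O(t^{-j}\rho(t)^3).
\]
The first claim follows from \eqref{eq:cX} and \eqref{eq:Ratner}. Since $c^\alpha_{-t}(f,\ell)=c^\alpha_t(\ell,f)$, the function $(1+|t|)^{j-1}\partial_t^jc^\alpha_t(f,\bar f)$ is then integrable on $\R$ for every $j\geq 1$. Hence the spectral measure of $f$, multiplied by $\xi^j$, has a density with $j-1$ continuous derivatives in $\xi$.
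\end{proof}

\section{Proof of Proposition \ref{prop:iterated}}

\subsection{The dyadic argument}

The following lemma is a stationary version of the estimate behind Lyons' extension theorem \cite{Lyo}. It does not use compactness.

\begin{lemma}\label{lem:dyadic}
Let $k\geq2$, $p\in[k,\infty]$ and $\gamma>1/k$. Let $Q>0$ be such that $t^{-\gamma}Q(t)$ is nondecreasing on $\R_{>0}$. Let $\mathbf w$ be a word of length $k$ with $\|w_i\|_\infty\ll1$. Suppose that $\|I_t(\mathbf w')\|_{p/i}\ll Q(t)^i$ for all $t>0$, whenever $\mathbf w'$ consists of $i$ consecutive letters of $\mathbf w$ and $0<i<k$. Then $\|I_t(\mathbf w)\|_{p/k}\ll Q(t)^k$ for all $t>0$.
\end{lemma}

\begin{proof}
Splitting the simplex at $t/2$ gives Chen's identity
\[
I_t(\mathbf w)=\sum_{i=0}^kI_{t/2}(w_1,\dots,w_i)\cdot I_{t/2}(w_{i+1},\dots,w_k)\circ\horo_{t/2}.
\]
By H\"older's inequality, $y(t)=\|I_t(\mathbf w)\|_{p/k}$ satisfies $y(t)\leq2y(t/2)+CQ(t)^k$. Therefore
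\[
y(t)\leq2^my(2^{-m}t)+CQ(t)^k\sum_{i<m}2^{i(1-k\gamma)}.
\]
The series converges. The first term tends to $0$ as $m\to\infty$, since $y(t)\ll t^k$.
\end{proof}

Part (a) of Proposition \ref{prop:iterated} follows by induction on $k$ from Lemmas \ref{lem:ergodic} and \ref{lem:dyadic}, with $p=\infty$ and $Q(t)=t^\gamma$. For part (b) we take $Q=R$ and $\gamma=1/2$. The inductive step then works for $k\geq3$, so only the case $k=2$ remains.

\subsection{Double integrals}

Let $v,w$ have zero average and $W^4$-norm at most $1$. We must show that $\|I_t(v,w)\|_\infty\ll R(t)^2$. This is clear for $t\leq1$, so let $t\geq 1$. By \eqref{eq:J2} and Lemma \ref{lem:corr}(a),
\[
|J_t(v,w)|=\Big|\int_0^t\!\!\int_0^uc_r(w,v)\diff r\diff u\Big|\ll R(t)^2.
\]
It therefore suffices to show that $I_t(v,w)$ is within $O(R(t)^2)$ of a constant function on $M$.

For a test function $\psi$ on $(0,1)$ and $s\geq0$, put
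\[
v^\psi_s=\int_0^1\psi(u)\,v\circ\horo_{su}\diff u.
\]

\begin{lemma}\label{lem:smooth}
We have $\|v^\psi_s\|_\infty\ll\rho(s)\|v\|_{W^3}$ for $s>0$, and $\|v^\psi_s\circ\geo_{-\log s}\|_{\Cb^1}\ll\rho(s)\|v\|_{W^4}$ for $s\geq1$.
\end{lemma}

\begin{proof}
The first bound follows from $v^\psi_s=-s^{-1}\int\psi'(u)\,S_{su}v\diff u$ and Lemma \ref{lem:ergodic}. For the second, write
\[
\hat v=v^\psi_s\circ\geo_{-\log s}=\int_0^1\psi(u)\,v\circ\geo_{-\log s}\circ\horo_u\diff u.
\]
Differentiate using \eqref{eq:comm}, and integrate the $U$-derivatives by parts in $u$. The functions $U\hat v$, $X\hat v$ and $V\hat v$ are the compositions with $\geo_{-\log s}$ of
\[
-v^{\psi'}_s,\qquad(Xv)^\psi_s-v^{(u\psi)'}_s,\qquad s^{-1}(Vv)^\psi_s-2(Xv)^{u\psi}_s+v^{(u^2\psi)'}_s,
\]
respectively. The first bound applies to each term.
\end{proof}

Fix $\psi$ with $\int\psi=1$. Abbreviate $v_s=v^\psi_s$ and $\tilde v_s=v^{u\psi}_s$, and likewise for $w$. Then $v_0=v$ and $\partial_sv_s=U\tilde v_s$. Integrating the $U$-derivatives along the orbit, we find
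\[
\partial_sI_t(v_s,w_s)=S_t\Omega_s-\tilde v_s\cdot S_tw_s+\tilde w_s\circ\horo_t\cdot S_tv_s,\qquad\text{where}\quad\Omega_s=\tilde v_sw_s-v_s\tilde w_s.
\]
We integrate this identity over $s\in[0,t]$. By Lemma \ref{lem:smooth}, $\|I_t(v_t,w_t)\|_\infty\ll t^2\rho(t)^2=R(t)^2$. The last two terms contribute $\ll R(t)\int_0^t\rho(s)\diff s\ll R(t)^2$. The range $s\leq1$ of the first term contributes $\ll t\leq R(t)^2$. Hence
\begin{equation}\label{eq:area}
I_t(v,w)=-\int_1^tS_t\Omega_s\diff s+O(R(t)^2).
\end{equation}

There is $\delta>0$ such that
\[
\|A_rG-\vol(G)\|_\infty\ll r^{-\delta}\|G\|_{\Cb^1}\qquad\text{for all }G\in\Cb^1(M),\ r\geq1.
\]
Indeed, mollify $G$ at scale $\epsilon$. Lemma \ref{lem:ergodic} bounds the left-hand side by a multiple of $(\epsilon+\epsilon^{-2}\rho(r))\|G\|_{\Cb^1}$, and we take $\epsilon=\rho(r)^{1/3}$.

We apply this to $G=\Omega_s\circ\geo_{-\log s}$, which has $\Cb^1$-norm $O(\rho(s)^2)$ by Lemma \ref{lem:smooth}. Since $A_t\Omega_s=(A_{t/s}G)\circ\geo_{\log s}$, we get
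\[
\|S_t\Omega_s-t\vol(\Omega_s)\|_\infty\ll t\rho(s)^2\Big(\frac st\Big)^\delta\leq\frac{R(t)^2}{s}\Big(\frac st\Big)^\delta\qquad(1\leq s\leq t).
\]
The integral of the right-hand side over $s\in[1,t]$ is $O(R(t)^2)$. By \eqref{eq:area}, the function $I_t(v,w)$ is constant up to $O(R(t)^2)$. This proves Proposition \ref{prop:iterated}. \qed

\section{Optimality of the error term}

We prove Proposition \ref{prop:sharp} by bounding $\cT_1$ from below. Choose Laplace eigenfunctions $\varphi_1,\varphi_2,\varphi_3$ on $\Gamma\backslash\mathbb H$ with $\vol(\varphi_1\varphi_2\varphi_3)\neq0$, as follows. In case (b), take them all equal to $\varphi$. In case (a), take $\varphi_1=\varphi_2$ real and non-constant. Then $\varphi_1^2$ is non-constant, so a suitable non-constant $\varphi_3$ exists. In both cases the eigenvalues are $\lambda_i(1-\lambda_i)$, with $\Re\lambda_i=(1+\nu_0)/2$.

The smooth vectors of the representation generated by $\varphi_i$ are the image of a continuous equivariant map $\iota_i$, defined on the smooth densities $\psi(\xi)|\diff\xi|^{\lambda_i}$ on $\mathbb P^1(\R)$. It sends $(1+\xi^2)^{-\lambda_i}$ to $\varphi_i$, and $(\iota_i\psi)\circ\horo_t=\iota_i(\psi(\cdot-t))$. Put $\Sigma=\lambda_1+\lambda_2+\lambda_3$, $\beta_i=\Sigma-2\lambda_i-1$, and
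\[
\cK(\xi)=|\xi_2-\xi_3|^{\beta_1}\,|\xi_1-\xi_3|^{\beta_2}\,|\xi_1-\xi_2|^{\beta_3}.
\]
The following description of invariant trilinear forms is classical, see \cite{BR}. We recall the argument for our parameters.

\begin{lemma}\label{lem:tri}
There are constants $\kappa_+,\kappa_-$, not both zero, such that
\[
\int_M\prod_{i=1}^3\iota_i\psi_i\,\vol=\int_{\R^3}\kappa(\xi)\,\cK(\xi)\prod_{i=1}^3\psi_i(\xi_i)\diff\xi,
\]
where $\kappa(\xi)=\kappa_\pm$ according to the sign of the permutation that orders $\xi_1,\xi_2,\xi_3$.
\end{lemma}

\begin{proof}
The left-hand side is a nonzero invariant distribution on $\mathbb P^1(\R)^3$. The density $\cK\prod|\diff\xi_i|^{1-\lambda_i}$ is invariant. It is locally integrable, because $\Re\beta_i\geq-1/2$. The group has two open orbits, given by the two signs, and on each of them an invariant distribution is a multiple of $\cK$. So, for suitable $\kappa_\pm$, the difference of the two sides is invariant and supported on the diagonals.

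A nonzero homogeneous distribution supported at the origin of $\R^d$ has degree at most $-d$. The group is transitive on pairs $\xi_2\neq\xi_3$. Over these pairs, the difference is therefore determined by its restriction to the slice $(\xi_2,\xi_3)=(0,\infty)$. Like $\cK$, this restriction is homogeneous of degree $\beta_3$ in $\xi_1$, so it vanishes near $\xi_1=0$. By symmetry, the difference is supported on $\xi_1=\xi_2=\xi_3$. Being translation invariant, it defines a distribution supported at the origin of $\R^2$, of degree $\Sigma-3$. It vanishes, since $\Re\Sigma-3>-2$.
\end{proof}

Take $L=\iota_1\psi$, $a=\iota_2\psi$ and $F=\iota_3\psi$, allowing $a$ to be complex for the moment. Then $\cT_1=-m'$, where
\[
m(t)=\int_MS_ta\cdot F\circ\horo_t\cdot L\,\vol=\int_{\R^3}\prod_i\psi(\xi_i)\int_0^t(\kappa\cK)(\xi_1,\xi_2+r,\xi_3+t)\diff r\diff\xi .
\]
We claim that $|m(t)|\gg t\rho(t)^3$ for large $t$, if $\psi$ is well chosen.

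\smallskip\noindent\textbf{Case (a).}
After permuting the $\varphi_i$, we may assume that $\kappa_+\neq0$. Let $\psi$ be compactly supported in $\R$, with $\int\psi=1$. Substituting $r=tu$, we get
\[
t^{2-\Sigma}m(t)\longrightarrow\kappa_+\int_0^1u^{\beta_3}(1-u)^{\beta_1}\diff u.
\]
This Beta integral is a quotient of Gamma values in the right half-plane, so it is nonzero. Thus $|m(t)|\gg t^{-1/2}$.

\smallskip\noindent\textbf{Case (b).}
The trilinear form is symmetric, so $\kappa_+=\kappa_-\neq0$. Take $\psi=(1+\xi^2)^{-\lambda_1}$. The integrand is now $\kappa_+$ times a positive function. Restricting to $r\in[t/3,2t/3]$ and $|\xi_i|\leq t/10$ gives
\[
|m(t)|\gg t^{3\lambda_1-2}\Big(\int_{-t/10}^{t/10}\psi\Big)^3\gg t\rho(t)^3 .
\]

\smallskip
It follows that $m'$ is not $o(\rho^3)$. Indeed, suppose it were. If $\nu_0>1/3$, integration from $1$ gives $m=o(t\rho^3)$. If $\nu_0<1/3$, then $m=\partial_t^2J_t(L,a,F)=O(t\rho^3)$ tends to $0$, by Proposition \ref{prop:iterated} and the proof of Lemma \ref{lem:T}. Integration from infinity then gives $m=o(t\rho^3)$. Both contradict the claim, and $\nu_0=1/3$ is the excluded value $\mu_0=2/9$.

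Since $m$ is linear in $a$, we may replace $a$ by a small multiple of its real or imaginary part, keeping $m'\neq o(\rho^3)$. Set $\alpha=1+a>0$, $f=F/\alpha$ and $\ell=L/\alpha$. Theorem \ref{thm:expansion} with $n=2$ gives $c^\alpha_t(f,\ell)-c_t(F,L)=-m'(t)+O(\rho(t)^4)$, which proves Proposition \ref{prop:sharp}. \qed

\begin{remark}
Case (b) does occur. On a surface of genus $3$, pinch a geodesic which cuts off a quarter of the area, keeping the other Fenchel--Nielsen coordinates fixed. Then $\mu_0\to0$, while the next eigenvalue $\mu_1$ stays bounded below \cite{SWY}. Hence the normalized eigenfunction $\varphi$ is close in $L^2$, up to sign, to the function equal to $\sqrt3$ and $-1/\sqrt3$ on the two sides. Integration by parts gives $\|\nabla(\varphi^2)\|_2^2=\frac43\mu_0\|\varphi^2\|_2^2$. If $\vol(\varphi^3)=0$, it follows that $\mu_1\|\varphi^2-1\|_2^2\leq\frac43\mu_0(1+\|\varphi^2-1\|_2^2)$. Then $\varphi^2$ is close to $1$, a contradiction.
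\end{remark}

\section{Non-compact spaces}

\subsection{Proof of Theorem \ref{thm:general}}

Uniform bounds on ergodic integrals are no longer available. In \cite{Rav3} they are replaced by $L^2$ bounds. Our argument calls for $L^3$.

\begin{lemma}\label{lem:L3}
If $\vol(w)=0$ and $\|w\|_{\Cb^1}\leq1$, then $\|A_tw\|_3^3\ll E(t)$ for $t\geq1$.
\end{lemma}

\begin{proof}
If $\mu_0<1/4$, Lemma \ref{lem:ergodic} gives $\|A_tw\|_3^3\leq\|A_tw\|_2^2\ll t^{-1+\nu_0}$. It remains to treat the case where $\Spec(\square)\cap(0,1/4)$ is finite, possibly empty.

Let $\mathsf D_zy(T)=y(T+1)-e^zy(T)$. Let $\mathsf D$ be the product of $\mathsf D_{-1/2}$ and of the $\mathsf D_{z_+(\mu)}$ for $\mu\in\Spec(\square)\cap(0,1/4)$. Then
\[
|\mathsf Dq_\mu(T)|+|\mathsf Dq_\mu'(T)|\ll e^{-T/2},
\]
uniformly on the positive spectrum. For $\mu<1/4$, this holds because $\mathsf D$ annihilates $e^{z_+T}$. For $\mu=1/4+\vartheta^2$, it follows from $q_\mu=e^{-T/2}\sin(\vartheta T)/\vartheta$ and $|\sin\vartheta(T+1)-\sin\vartheta T|\leq\vartheta$.

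Solving \eqref{eq:odeP} as in Lemma \ref{lem:ergodic}, we deduce that $\|\mathsf DP_Tw\|_2\ll e^{-T/2}$. Since $\|\mathsf DP_Tw\|_\infty\ll1$, we get $\|\mathsf DP_Tw\|_3\ll e^{-T/3}$. Now remove the factors of $\mathsf D$ in increasing order of $z$, using
\[
\|y(T)\|_3\ll e^{zT}\sup_{[0,1]}\|y\|_3+\sum_{0\leq i\leq T-1}e^{zi}\,\|\mathsf D_zy(T-1-i)\|_3 .
\]
The numbers $z$ are distinct, and the largest is $-(1-\nu_0)/2$. Hence $\|P_Tw\|_3\ll e^{-T/3}+e^{-(1-\nu_0)T/2}$, with an extra factor $1+T$ when the two exponents agree, that is, when $\mu_0=2/9$.
\end{proof}

Put $Q(t)=tE(t)^{1/3}$ for $t\geq1$, and $Q(t)=t$ for $t\leq1$. Then $t^{-2/3}Q(t)$ is nondecreasing. For $w$ as in Lemma \ref{lem:L3},
\begin{equation}\label{eq:L34}
\|S_tw\|_3\ll Q(t),\qquad\|S_tw\|_4\ll t^{1/4}Q(t)^{3/4}.
\end{equation}
Let $\Delta_{m,i}w$ be the integral of $w\circ\horo_r$ over the $i$-th of the $2^m$ dyadic subintervals of $[0,Kt]$, and set
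\[
\cV_tw=\sum_{m\geq0}\Big(\sum_i|\Delta_{m,i}w|^{7/4}\Big)^{4/7}.
\]
Up to endpoints, every subinterval of $[0,Kt]$ is a disjoint union of dyadic intervals, at most two of each generation. So $2\cV_tw$ bounds the $\frac74$-variation of $r\mapsto S_rw$ on $[0,Kt]$, and in particular its supremum. By Minkowski's inequality,
\begin{equation}\label{eq:V}
\|\cV_tw\|_3\leq\sum_m2^{4m/7}\max_i\|\Delta_{m,i}w\|_3\ll\sum_m2^{4m/7-2m/3}\,Q(t)\ll Q(t).
\end{equation}

Apply Lemma \ref{lem:key}(b) with $N=3$. By \eqref{eq:V},
\[
|c^\alpha_t(f,\ell)-\cT_0(t)-\cT_1(t)-\cT_2(t)|\ll E(t).
\]
Next use \eqref{eq:L34} and Lemma \ref{lem:dyadic}, with $(p,\gamma)=(3,2/3)$ and with $(p,\gamma)=(4,3/4)$. For zero-average letters bounded in $\Cb^1$, we get $|J_t|\ll Q(t)^3$ for words of length $3$, and $|J_t|\ll tQ(t)^3$ for words of length $4$. By Lemma \ref{lem:T}, both $\cT_1$ and $\cT_2$ are $O(E(t))$. This proves the comparison, and the bound on $c^\alpha_t(f,\ell)$ follows from \eqref{eq:Ratner}. \qed

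\subsection{Coordinates in a cusp}

Let $\Gamma$ be as in Theorem \ref{thm:cusps}. Given a cusp, conjugate $\Gamma$ so that its stabilizer is $\Gamma_\infty=\pm\exp(\Z U)$. To a matrix $\left(\begin{smallmatrix}*&b\\y_1&y_2\end{smallmatrix}\right)$ with $y_2>0$ we attach $(y_1,y_2,\theta)$, where $\theta=b/y_2\in\R/\Z$. These are coordinates on a subset of full measure of $\Gamma_\infty\backslash\SL_2(\R)$. Haar measure is proportional to $\diff y_1\diff y_2\diff\theta$, and
\begin{equation}\label{eq:coord}
U=y_1\partial_{y_2}+y_2^{-2}\partial_\theta,\qquad X=\tfrac12(y_1\partial_{y_1}-y_2\partial_{y_2}).
\end{equation}
The regions $y_1^2+y_2^2<1$ of the various cusps embed disjointly in $M$. Define the height $H$ to be $(y_1^2+y_2^2)^{-1}$ on these regions, and $1$ elsewhere. Then $\vol\{H>y\}\ll1/y$, and $H(xg)\ll H(x)$ for $g$ in a compact set.

\subsection{Proof of Theorem \ref{thm:cusps}(a)}

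Let $D(t)=c^\alpha_t(f,\ell)-c_t(F,L)$. Here $E(t)=t^{-1}$, and $\sigma_1\geq\inf(\alpha-X\alpha)>0$. The proof of Theorem \ref{thm:general}, with Lemma \ref{lem:key}(a) for $j=0,1$, gives $D=O(t^{-1})$ and $D'=O(t^{-2})$.

Apply \eqref{eq:J2} to the flow $\horo^{\alpha_\eps}_t$ and the word $(L/\alpha_\eps,a/\alpha_\eps,F/\alpha_\eps)$. It shows that $\Pi_\eps(S\Phi)$ is the second derivative of the inner integral in
\[
G(t)=\int_0^1\!\!\int_MI_{\tau_\eps(x,t)}(L,a,F)(x)\,\alpha_\eps(x)\,\vol\diff\eps .
\]
By \eqref{eq:Taylor} with $N=1$, we have $D=-G'''$.

It suffices to prove that $G(t)/t^2$ converges. In that case $u\mapsto t^{-2}G(tu)$ converges locally uniformly to a multiple of $u^2$. So $u\mapsto tD(tu)$ tends to $0$ as a distribution on $\R_{>0}$. These functions are locally equicontinuous, and hence $tD(t)\to0$.

For $\epsilon>0$, we split the integral over $M$ into the set $M_{t,\epsilon}=\{H\circ\geo_{\log t}\leq\epsilon t\}$ and its complement.

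\smallskip\noindent\textbf{The set $M_{t,\epsilon}$.}
Fix $\delta$ with $1/3<\delta<(1-\nu_0)/2$. Str\"ombergsson's theorem \cite[Theorem 1]{Str} implies that, for zero-average $w\in\Cb^\infty(M)$ and all large $t$,
\[
|A_tw(x)|\ll_w\big(H(\geo_{\log t}x)/t\big)^\delta\qquad\text{for all }x\in M.
\]
For fixed $m$ and large $t$, it follows from \eqref{eq:comm} that $|\Delta_{m,i}w|\ll_{m,w}t\,(H\circ\geo_{\log t}/t)^\delta$. Therefore
\[
\|\Delta_{m,i}w\|_{L^3(M_{t,\epsilon})}\ll_{m,w}\epsilon^{\delta-1/3}\,t^{2/3}.
\]
By dominated convergence in the series \eqref{eq:V},
\[
\lim_{\epsilon\to0}\ \limsup_{t\to\infty}\ t^{-2/3}\|\cV_tw\|_{L^3(M_{t,\epsilon})}=0.
\]
Since $7/4<2$, Young's inequality \cite{You} gives $\sup_{r\leq Kt}|I_r(L,a,F)|\ll\cV_tL\cdot\cV_ta\cdot\cV_tF$. So the upper limit in $t$ of the modulus of the contribution of $M_{t,\epsilon}$ to $G(t)/t^2$ tends to $0$ with $\epsilon$.

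\smallskip\noindent\textbf{The complement.}
For $t>1/\epsilon$, it is the disjoint union over the cusps of the sets $(ty_1)^2+y_2^2<1/\epsilon$. These embed in $M$, because their images under $\geo_{\log t}$ do. Substitute $y_1=p/t$. The measure becomes a multiple of $t^{-1}\diff p\diff y_2\diff\theta$ on a fixed bounded domain.

Fix $(p,y_2,\theta)$. By \eqref{eq:coord}, at time $ut$ the second coordinate is $y_2+pu$, and $\theta$ rotates with speed $t(y_2+pu)^{-2}$ in the variable $u$. We average over $\theta$, away from the at most one value of $u$ where $y_2+pu=0$. For bounded continuous $w$ this gives, locally uniformly in $u$,
\[
t^{-1}S_{ut}w\longrightarrow\int_0^u\!\!\int_0^1w(0,|y_2+pu'|,\theta')\diff\theta'\diff u'.
\]
These paths are uniformly Lipschitz, so their iterated integrals converge as well. So do $\tau_\eps(x,t)/t$ and $\alpha_\eps(x)$. Thus the bounded function $t^{-3}I_{\tau_\eps}(L,a,F)\,\alpha_\eps$ converges pointwise, and the contribution of the complement to $G(t)/t^2$ has a limit.

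\smallskip
As $\epsilon$ is arbitrary, $G(t)/t^2$ converges. \qed

\subsection{Proof of Theorem \ref{thm:cusps}(b)}

We choose $\alpha$ so that an interval of closed horocycles all have the same period. Work in one cusp, and let $B=\{|y_1|\leq1/2,\ 1/8\leq y_2\leq1/4\}$. Take smooth functions $\zeta,u\geq0$ such that:
\begin{itemize}
\item $\zeta$ is supported in $(-1/2,1/2)$, equals $1$ on $[-1/4,1/4]$, and satisfies $y\zeta'(y)\leq0$;
\item $u$ is supported in $(1/8,1/4)$ and satisfies $-yu'(y)\leq2$, with equality on some interval $(p_1,p_2)$.
\end{itemize}
Put $\alpha=\alpha_*\exp(\zeta(y_1)u(y_2))$ on $B$ and $\alpha=\alpha_*$ elsewhere, where $\alpha_*$ is the normalizing constant. By \eqref{eq:coord}, $X\log\alpha\leq1$. Thus $\alpha-X\alpha\geq0$ everywhere, and $\alpha-X\alpha=\alpha_*$ outside $B$.

On $B_0=\{|y_1|<1/4,\ p_1<y_2<p_2\}$ we have $\alpha=\kappa y_2^{-2}$ for some $\kappa>0$. With $z=-1/y_2$, on this set
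\[
U_\alpha=\kappa^{-1}(y_1\partial_z+\partial_\theta),\qquad\vol_\alpha=\mathrm{const}\cdot\diff y_1\diff z\diff\theta .
\]
Let $f_0=e^{2\pi i\theta}\chi(y_1)\psi(z)$ be smooth and compactly supported in $B_0$, where $\chi,\psi$ are real, $\chi=1$ near $0$, and $\int\psi\neq0$. Let $\ell=\bar f_0$, and let $\Phi$ be the function associated with $(f_0,\ell)$.

If $x$ and $\horo_rx$ both lie in $B_0$, then $y_2(x)+ry_1(x)\notin\{p_1,p_2\}$. So $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is the restriction of $\Phi$ to the set where $y_2+ry_1\in(p_1,p_2)$, and both parts are smooth with bounded $Z$-derivatives. The first part corresponds to orbit segments which stay in $B_0$. With $\omega=2\pi/\kappa$, for large $t$ we have
\[
\Pi_1\Phi_1(t)=\mathrm{const}\cdot e^{i\omega t}\iint\chi(y_1)^2\,\psi(z+ty_1/\kappa)\,\psi(z)\diff y_1\diff z=C\,t^{-1}e^{i\omega t},\qquad C\neq0.
\]

On the support of $\Phi_2$, the points $x$ and $\horo_rx$ belong to different visits of the orbit to $B$. A visit with first coordinate $y_1$ lasts for horocycle time $1/(8|y_1|)$. It is preceded and followed by equally long periods outside $B$, with $y_2$ in $(0,1/8)$ or in $(1/4,3/8)$. Each gap between two visits is thus at least as long as either of them. So the segment from $x$ to $\horo_rx$ spends at least a third of its time outside $B$, and $\sigma_1\geq\alpha_*/3$. Lemma \ref{lem:shear} gives $\partial_t^2\Pi_1\Phi_2=O(t^{-2})$.

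For $f=-(C\omega^2)^{-1}U_\alpha^2f_0$, we conclude that
\[
c^\alpha_t(f,\ell)=-(C\omega^2)^{-1}\partial_t^2\Pi_1\Phi(t)=t^{-1}e^{i\omega t}+O(t^{-2}).
\]
On the other hand, $c_t(\alpha f,\alpha\ell)$ is a multiple of $\partial_tc_t(U_\alpha f_0,\alpha\ell)$. This is $o(t^{-1})$ by \eqref{eq:cX} and the mixing of the horocycle flow. \qed

\end{document}
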